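\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\N}{\mathsf N}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\hth}{\widehat\theta}
\newcommand{\hg}{\widehat g}
\newcommand{\hv}{\widehat v}
\newcommand{\hz}{\widehat\zeta}
\newcommand{\htau}{\widehat\tau}
\newcommand{\bv}{\bar v}
\newcommand{\bg}{\bar g}
\newcommand{\cA}{\mathcal A}
\newcommand{\Po}{\mathrm{Po}}
\DeclareMathOperator*{\argmin}{arg\,min}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}

\title{Optimal rates for the distribution of the Lasso\\ with general Gaussian designs}
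\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When the number of covariates $p$ is comparable to the sample size $n$, the Lasso with a correlated Gaussian design is approximately distributed as a penalized estimator in a simpler fixed-design model. Celentano, Montanari and Wei proved this with an error of order $n^{-1/4}$, and suggested that the true order is $n^{-1/2}$.

We prove that it is. The two estimators can be coupled so that their distance has sub-Gaussian tails at scale $n^{-1/2}$. This holds for every convex penalty with a unique minimizer. The constants depend on the dimension, the covariance and the signal only through the two parameters of the fixed-design model. Simultaneously over the regularization parameter, the error for the Lasso is $\sqrt{(\log n)/n}$, and the logarithm is necessary. The simultaneous bound extends down to zero regularization when $n/p$ stays away from one. The proofs rest on an exact likelihood ratio between the estimator and the minimizer of Gordon's auxiliary problem.

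As an application, we show that every coordinate of the debiased Lasso is asymptotically normal.
\end{abstract}

\section{Introduction}

A distributional approximation is useful for inference only if its error is no larger than the fluctuations it describes. In high-dimensional regression those fluctuations are of order $n^{-1/2}$. The exact characterizations developed over the last fifteen years identify the correct deterministic limits, but their known error bounds are much larger than this.

We observe
\begin{equation}\label{eq:model}
y=X\theta^*+\sigma z,\qquad z\sim\N(0,I_n),\quad \sigma>0,
\end{equation}
where the rows of $X\in\R^{n\times p}$ are i.i.d.\ $\N(0,\Sigma)$ and independent of $z$, and $\Sigma$ is invertible. For a convex penalty $h$ we study
\begin{equation}\label{eq:est}
\hth\in\argmin_{\theta\in\R^p}\Big\{\frac1{2n}\|y-X\theta\|^2+h(\theta)\Big\}.
\end{equation}
The Lasso is the case $h(\theta)=\lambda\|\theta\|_1/\sqrt n$.

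\paragraph*{Distribution theory for the Lasso.}
For $\Sigma=I_p$, the limiting behavior of the Lasso was found in \cite{BM} through approximate message passing (AMP). A second route is Gordon's inequality \cite{Gordon}, in the convex form of \cite{TOH}. It gave non-asymptotic results for $\Sigma=I_p$ in \cite{MM}, and for general $\Sigma$ in the paper of Celentano, Montanari and Wei \cite{CMW}. The main theorem of \cite{CMW} compares $\hth$ with a fixed-design estimator $\hth^f$. Above the Donoho--Tanner phase transition, and for every $1$-Lipschitz $\phi$,
\begin{equation}\label{eq:cmw}
\P\Big(\exists\lambda\in[\lambda_{\min},\lambda_{\max}]:\ |\phi(\hth)-\E\phi(\hth^f)|>\eps\Big)\le \frac C{\eps^4}e^{-cp\eps^4}.
\end{equation}
Up to logarithms the rate is $n^{-1/4}$. The authors attribute it to their method and suggest that $n^{-1/2}$ is correct \cite[Section 4.2]{CMW}.

The best improvement we know is due to Li and Wei \cite{LW}. For $\Sigma=I_p$ they obtain the rate $n^{-1/3}\log n$ for the AMP iterates associated with the optimally tuned Lasso. Reeves \cite{Reeves} reaches the scale $n^{-1/2}$ for first-order methods, with constants that grow exponentially in the number of iterations. Other results at this scale concern particular scalar quantities. Examples are the risk estimates of \cite{Bellec}, and the linear functionals of smooth, strongly convex estimators in \cite{Louart}. The bounds of \cite{LS} determine the Lasso risk for diagonal $\Sigma$ up to constant factors.

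This paper determines the optimal form of \eqref{eq:cmw}. For a fixed $\lambda$ the right-hand side is $Ce^{-cn\eps^2}$. Simultaneously in $\lambda$ it is $C\eps^{-1}e^{-cn\eps^2}$. Neither of the resulting rates can be improved. The first bound holds for general convex penalties, with no restriction on $p$ or on the spectrum of $\Sigma$. The second allows $\lambda_{\min}=0$ unless $n/p$ is close to one.

\paragraph*{Distribution theory for the debiased Lasso.}
Put $k=\|\hth\|_0$, $\hz=1-k/n$, and
\[
\hth^{\rm d}=\hth+\frac{\Sigma^{-1}X^\top(y-X\hth)}{n\hz},\qquad \htau=\frac{\|y-X\hth\|}{\sqrt n\,\hz}.
\]
In \cite{CMW} these quantities are controlled at rate $n^{-1/6}$, which says little about a given coordinate. Bellec and Zhang \cite{BZ} proved that $\hth^{\rm d}_j$ is asymptotically normal for most $j$, namely where the error $\hth_j-\theta_j^*$ is negligible. They also found that the variance is inflated on the remaining coordinates. Normality on those coordinates is stated as an open problem in \cite[Section 4.6]{CMW}. We improve the rate to $n^{-1/2}$ and prove normality for every coordinate.

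\paragraph*{Notation.}
We write $\|\cdot\|$ for the Euclidean norm, $\|w\|_\Sigma=\|\Sigma^{1/2}w\|$, and $\delta=n/p$. The standard Gaussian measure on $\R^{p+1}$ is $\gamma$. We put $(n)_k=n(n-1)\cdots(n-k+1)$ and $\Po_\mu(j)=e^{-\mu}\mu^j/j!$, with $\Po_\mu(j)=0$ for $j<0$. The positive constants $C,c,c'$ may change from line to line. They depend only on the constants in the assumption in force.

\section{A first look at the results}

The fixed-design model of \cite{CMW} has two parameters $\tau,\zeta>0$. For $g\sim\N(0,I_p)$, let
\[
y^f=\Sigma^{1/2}\theta^*+\frac{\tau}{\sqrt n}g,\qquad
\hth^f=\argmin_\theta\Big\{\frac\zeta2\|y^f-\Sigma^{1/2}\theta\|^2+h(\theta)\Big\},\qquad
\hth^{f,\rm d}=\Sigma^{-1/2}y^f .
\]
The error $v^f(g)=\Sigma^{1/2}(\hth^f-\theta^*)$ is a proximal map evaluated at $\tau g/\sqrt n$, so it is $\tau/\sqrt n$-Lipschitz in $g$. We always take $(\tau,\zeta)=(\tau^*,\zeta^*)$ to be a solution of the \emph{fixed-point equations}
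\begin{equation}\label{eq:fp}
\tau^2=\sigma^2+\E\|v^f\|^2,\qquad \zeta=1-\frac{\E\ip g{v^f}}{\tau\sqrt n}.
\end{equation}
Any solution has $\tau^*\ge\sigma$ and $\zeta^*\le1$. For the Lasso the solution exists and is unique, and $1-\zeta^*=\E\|\hth^f\|_0/n$ \cite[Sections 2 and 4.1]{CMW}.

The table compares the errors of the approximation for the Lasso. Logarithms are omitted from the middle column.
\begin{center}
\begin{tabular}{lcc}
Quantity & \cite{CMW} & This paper\\ \hline
Lipschitz functions of $\hth$ and of the residual & $n^{-1/4}$ & $n^{-1/2}$\\
Lipschitz functions of $\hth$, simultaneously in $\lambda$ & $n^{-1/4}$ & $\sqrt{(\log n)/n}$\\
$\|\hth\|_0/n$, $\htau$, and Lipschitz functions of $\hth^{\rm d}$ & $n^{-1/6}$ & $n^{-1/2}$
\end{tabular}
\end{center}

All of these improvements have one source. We construct from the data a vector $\hg\in\R^{p+1}$ such that $\hth$ solves Gordon's auxiliary problem \emph{exactly}, with $\hg$ in place of the Gaussian input. We then compute the density of $\hg$ with respect to $\gamma$. It is a multiple of an average of Poisson probabilities, and it is at most $6/\sqrt{\zeta^*}$ outside an exponentially unlikely event. Gaussian concentration therefore transfers to $\hth$ at the cost of a constant factor.

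\section{Preliminaries}

\paragraph*{Gaussian width.}
Let $L^2$ be the space of square-integrable $\R^p$-valued functions of $g$. For $\bar\theta\in\R^p$ with support $S$, put
\[
F(v)=\ip{\sign\bar\theta}{\Sigma^{-1/2}v}+\|(\Sigma^{-1/2}v)_{S^c}\|_1 .
\]
The width introduced in \cite{CMW} is
\[
\mathcal G(\bar\theta,\Sigma)=\sup\big\{p^{-1/2}\ip gv_{L^2}:\ \|v\|_{L^2}\le1,\ \E F(v)\le0\big\}\le1 .
\]
Its square locates the Donoho--Tanner transition.

\paragraph*{Assumptions.}
We use two sets of conditions.
\begin{enumerate}
\item[(A)] The penalty $h:\R^p\to\R\cup\{+\infty\}$ is proper, convex and lower semicontinuous, and has exactly one minimizer. Equations \eqref{eq:fp} have a solution with $\tau^*\le K\sigma$ and $\zeta^*\ge\zeta_{\min}>0$.
\item[(B)] The estimator is the Lasso. The eigenvalues of $\Sigma$ lie in $[\kappa_{\min},\kappa_{\max}]\subset(0,\infty)$, and $0<\sigma_{\min}\le\sigma\le\sigma_{\max}$. For some $\bar\theta$ and some $\Delta_{\min}\in(0,1)$,
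\[
\|\theta^*-\bar\theta\|_1\le Mp/\sqrt n,\qquad \delta\ge\mathcal G(\bar\theta,\Sigma)^2+\Delta_{\min}.
\]
The parameter $\lambda$ belongs to $\Lambda$, where for fixed $0<\lambda_{\min}\le\lambda_{\max}$,
\[
\Lambda=(0,\lambda_{\max}]\ \text{ if } |\delta-1|\ge\Delta_{\min},\qquad \Lambda=[\lambda_{\min},\lambda_{\max}]\ \text{ otherwise.}
\]
\end{enumerate}
Under (A) the constants depend only on $K$ and $\zeta_{\min}$. The penalty may be any norm, the ridge penalty or the elastic net. Condition (B) is Assumption (A1) of \cite{CMW} with a larger range for $\lambda$.

\section{Main results}

\subsection{Control of the fixed-point parameters}

\begin{lemma}\label{lem:fp}
Under {\rm(B)} there is a constant $\tau_{\max}$ such that $\tau^*\le\tau_{\max}$ and $\zeta^*\ge c\lambda$ for all $\lambda\in\Lambda$.
\end{lemma}

For $\lambda\ge\lambda_{\min}$ this is in \cite{CMW}, and it shows that (B) then implies (A). The extension to small $\lambda$ is proved in Section~\ref{sec:fp}.

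\subsection{Control of the estimate and the residual}

\begin{theorem}\label{thm:main}
Assume {\rm(A)}. The data $(X,y)$ can be coupled with independent vectors $g\sim\N(0,I_p)$ and $\xi\sim\N(0,I_n)$ so that, for all $0<\eps<c'$,
\[
\P\Big(\|\hth-\hth^f\|_\Sigma+\frac{\|y-X\hth-\tau^*\zeta^*\xi\|}{\sqrt n}>\eps\tau^*\Big)\le Ce^{-cn\eps^2}.
\]
Consequently, if $\phi$ is $1$-Lipschitz for $\|\cdot\|_\Sigma$, then
\[
\P\big(|\phi(\hth)-\E\phi(\hth^f)|>\eps\tau^*\big)\le Ce^{-cn\eps^2}.
\]
\end{theorem}

\paragraph*{Comparison with earlier results.}
Besides the rate, Theorem~\ref{thm:main} differs from \eqref{eq:cmw} in two ways. A single coupling controls all test functions at once. Also, $p$ may be arbitrarily large relative to $n$, $\Sigma$ may be arbitrarily ill-conditioned, and $\theta^*$ need not be sparse. These features matter only through $\tau^*/\sigma$ and $\zeta^*$.

\paragraph*{Simultaneous control over $\lambda$.}
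We now show the dependence on $\lambda$ by a subscript.

\begin{theorem}\label{thm:unif}
Assume {\rm(B)}, and let $\phi:\R^p\to\R$ be $1$-Lipschitz. For all $0<\eps<c'$,
\begin{align}
\P\big(|\phi(\hth_\lambda)-\E\phi(\hth^f_\lambda)|>\eps\big)&\le C\min(\lambda^{-1/2},\sqrt n)\,e^{-cn\eps^2}\quad\text{for each }\lambda\in\Lambda,\label{eq:point}\\
\P\big(\exists\lambda\in\Lambda:\ |\phi(\hth_\lambda)-\E\phi(\hth^f_\lambda)|>\eps\big)&\le \frac C\eps\, e^{-cn\eps^2}.\label{eq:unif}
\end{align}
\end{theorem}

Thus the simultaneous error is $O(\sqrt{(\log n)/n})$. When $\delta\le1-\Delta_{\min}$ the bound persists as $\lambda\downarrow0$, where the Lasso tends to the minimum $\ell_1$-norm interpolator. The next result shows that both rates are attained within the class of models considered in \cite{CMW}.

\begin{proposition}\label{prop:lower}
Let $n=2p$, $\Sigma=I_p$, $\sigma=1$ and $\lambda_{\min}<\lambda_{\max}$. There is $\theta^*$ satisfying {\rm(B)} with $M=0$ for which the following hold.
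\begin{enumerate}
\item[(a)] For $\phi(\theta)=\theta_1$, all $\lambda\in\Lambda$ and all $\eps\le1$, the probability in \eqref{eq:point} is at least $ce^{-2n\eps^2}$.
\item[(b)] For some $1$-Lipschitz $\phi$, with probability tending to one as $n\to\infty$,
\[
\sup_{\lambda\in[\lambda_{\min},\lambda_{\max}]}|\phi(\hth_\lambda)-\E\phi(\hth^f_\lambda)|\ge c\sqrt{(\log n)/n}.
\]
\end{enumerate}
\end{proposition}

\begin{remark}
We do not know whether the prefactor in \eqref{eq:point} is needed. For a single $\lambda$ tending to zero it costs at most a factor $\sqrt{\log n}$ in the rate. We have not optimized the dependence on $K$ and $\zeta_{\min}$. The proofs use the Gaussian law of both the design and the noise.
\end{remark}

\subsection{Control of the sparsity and the debiased Lasso}

\begin{theorem}\label{thm:sparse}
Let $\hth$ be the Lasso and assume {\rm(A)}. Under the coupling of Theorem~\ref{thm:main}, for all $0<\eps<c'$, with probability at least $1-Ce^{-cn\eps^2}$,
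\[
\Big|\frac{\|\hth\|_0}n-(1-\zeta^*)\Big|\le\eps,\qquad |\htau-\tau^*|\le\eps\tau^*,\qquad
\|\hth^{\rm d}-\hth^{f,\rm d}\|_\Sigma\le(1+\sqrt{p/n})\,\eps\tau^*.
\]
\end{theorem}

The corresponding bounds in \cite{CMW} have $\eps^6$ in the exponent. For the sparsity, the exponent $\eps^2$ was proposed in \cite[Section 4.4]{CMW}.

\subsection{Inference on a single coordinate}

\begin{theorem}\label{thm:clt}
Consider a sequence of problems with $n\to\infty$ that satisfy {\rm(B)} with fixed constants and $\lambda\ge\lambda_{\min}$. For any deterministic $a_n\in\R^p$ with $\|\Sigma^{-1/2}a_n\|=1$,
\[
\frac{\sqrt n\,\ip{a_n}{\hth^{\rm d}-\theta^*}}{\big(\htau^2+\ip{a_n}{\hth-\hth^{\rm d}}^2/\hz\big)^{1/2}}\ \Longrightarrow\ \N(0,1).
\]
\end{theorem}

Taking $a_n$ proportional to a coordinate vector gives valid confidence intervals for every $\theta^*_j$ when $\Sigma$ is known. The form of the variance is due to Bellec and Zhang \cite{BZ}. What is new is normality when its second term does not vanish.

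\section{Main proof ingredients}\label{sec:ingr}

Write $G=X\Sigma^{-1/2}$, $v=\Sigma^{1/2}(\theta-\theta^*)$ and $\rho(v)=h(\theta^*+\Sigma^{-1/2}v)$. Then $\hv=\Sigma^{1/2}(\hth-\theta^*)$ minimizes $\|\sigma z-Gv\|^2/(2n)+\rho(v)$. Put
\[
r=\sigma z-G\hv,\qquad \widehat s=G^\top r/n\in\partial\rho(\hv),\qquad \widehat\beta=\|r\|/\sqrt n .
\]
To any triple $(v,s,\beta)$ with $s\in\partial\rho(v)$ and $\beta>0$ we attach
\[
\bv=(\sigma,v)\in\R^{p+1},\qquad \tau=\|\bv\|,\qquad \zeta=\beta/\tau,\qquad a=\beta+\ip sv/\beta .
\]
From now on $\tau$ and $\zeta$ without decoration have this meaning. For $\bg=(g_0,g)\in\R^{p+1}$, Gordon's auxiliary problem is the minimization of
\[
\mathcal L(v;\bg)=\frac12\Big(\|\bv\|-\frac{\ip\bg\bv}{\sqrt n}\Big)_+^2+\rho(v).
\]

\paragraph*{A comparison theorem for minimizers.}
Define
\begin{equation}\label{eq:Psi}
\Psi(v,s,\beta)=\sqrt n\Big(\frac\sigma\tau-\frac a\sigma,\ \frac s\beta+\frac v\tau\Big)\in\R^{p+1},\qquad \hg=\Psi(\hv,\widehat s,\widehat\beta).
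\end{equation}
If $\bg=\Psi(v,s,\beta)$, direct substitution gives
\begin{equation}\label{eq:kkt}
\tau-\ip\bg\bv/\sqrt n=\beta,\qquad s=\beta\big(g/\sqrt n-v/\tau\big).
\end{equation}
These are the optimality conditions for $\mathcal L(\cdot;\bg)$ at $v$. Since $\beta>0$, the objective is strictly convex near $v$, so $v$ is its only minimizer. By \eqref{eq:kkt}, $\Psi$ is therefore injective. In particular $\hv$ is the minimizer of $\mathcal L(\cdot;\hg)$.

\begin{theorem}\label{thm:comp}
Let $h$ be proper, convex and lower semicontinuous, with exactly one minimizer. Almost surely $\hth$ is unique and $r\ne0$. The direction $r/\|r\|$ is uniform and independent of $\hg$. The vector $\hg$ has a density $L$ with respect to $\gamma$. This density vanishes off the range of $\Psi$, and
\begin{equation}\label{eq:L}
L(\Psi(v,s,\beta))\le\min\big(3\zeta^{-1/2},\,4\sqrt n\big).
\end{equation}
For the Lasso, with $k=\|\theta^*+\Sigma^{-1/2}v\|_0$, we also have
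\begin{equation}\label{eq:Llasso}
L(\Psi(v,s,\beta))\le4\sqrt n\,\max\big\{\Po_{n\zeta}(n-k),\,\Po_{n\zeta}(n-k-1)\big\}.
\end{equation}
\end{theorem}

The exact value of $L$ is given in \eqref{eq:exact}. Gordon's inequality compares optimal \emph{values}, and passing from values to minimizers loses a square root. Theorem~\ref{thm:comp} compares the minimizers directly.

The proof is a Kac--Rice computation. Such computations have been used for empirical risk minimization at the exponential scale \cite{MBB,AMS}. For a given design, the joint density of the Lasso and its subgradient appears in \cite{Zhou,Tian}. Here we average over the design exactly, and the factors that depend on $p$ and $\rho$ cancel against those of the auxiliary problem.

\paragraph*{Control of the auxiliary problem.}
Let $\cA_\eps$ be the set of points $\bg=\Psi(v,s,\beta)$ such that
\[
\|v-v^f(g)\|\le\eps\tau^*,\qquad |\tau/\tau^*-1|\le\eps,\qquad |\beta/(\tau^*\zeta^*)-1|\le\eps .
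\]

\begin{proposition}\label{prop:aux}
Under either {\rm(A)} or {\rm(B)}, $\gamma(\cA_\eps^c)\le Ce^{-cn\eps^2}$ for all $0<\eps\le c'$.
\end{proposition}

Take $c'\le1/2$. On $\cA_{c'}$ we have $\zeta^*/3\le\zeta\le3$, and hence $L\le6/\sqrt{\zeta^*}$. The complement of $\cA_{c'}$ contains $\hg$ with probability at most $4\sqrt n\,Ce^{-cn}\le Ce^{-cn}$. So for every Borel set $\mathcal B$,
\begin{equation}\label{eq:transfer}
\P(\hg\in\mathcal B)\le\min\big(6/\sqrt{\zeta^*},\,4\sqrt n\big)\,\gamma(\mathcal B)+Ce^{-cn}.
\end{equation}

Theorem~\ref{thm:main} follows from this bound and a transport inequality. The Poisson factor in \eqref{eq:Llasso} gives Theorem~\ref{thm:sparse}. The density behind Theorem~\ref{thm:comp} also bounds the speed of the Lasso path, which gives Theorem~\ref{thm:unif}. Finally, it gives explicit likelihood ratios between nearby models, and these yield Theorem~\ref{thm:clt}.

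\appendix
\bigskip
\begin{center}\large\textbf{Supplement: proofs}\end{center}

A bound of the form $Ce^{-cn\eps^2}$ is trivial when $n\eps^2$ is bounded. We therefore assume that $n\eps^2$, and hence $n$, exceeds any constant we need. We also rescale $\eps$ by constants without comment.

\section{Preliminaries}

\subsection{The exact density of the estimator}

The map $x\mapsto(v,s)=(\mathrm{prox}_\rho(x),\,x-\mathrm{prox}_\rho(x))$ is a Lipschitz bijection from $\R^p$ onto the graph of $\partial\rho$. At almost every $x$, the Jacobian $J$ of $\mathrm{prox}_\rho$ is symmetric with eigenvalues $j_i\in[0,1]$. We index coordinates by an orthonormal eigenbasis of $J$. Multilinearity in the columns gives, for any matrix $W$,
\begin{equation}\label{eq:expand}
\det(I-J+WJ)=\sum_{S\subset[p]}w_S\det W_{SS},\qquad w_S=\prod_{i\in S}j_i\prod_{i\notin S}(1-j_i).
\end{equation}
For the Lasso, $J$ is almost everywhere the orthogonal projection onto
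\[
U=\Sigma^{1/2}\,\mathrm{span}\{e_j:\theta_j\neq0\},\qquad \theta=\theta^*+\Sigma^{-1/2}v,
\]
see \cite{TT}. The sum \eqref{eq:expand} then has a single term, with $|S|=\|\theta\|_0$.

Put $\Omega=I-vv^\top/\tau^2$ and
\[
A_S=\det\Omega_{SS}=1-\frac{\|v_S\|^2}{\tau^2},\qquad
B_S=\frac{s_S^\top\adj(\Omega_{SS})s_S}{\beta^2}=\frac{A_S\|s_S\|^2+\ip{s_S}{v_S}^2/\tau^2}{\beta^2}.
\]
Then
\begin{equation}\label{eq:AB}
\frac{\sigma^2}{\tau^2}\le A_S\le1,\qquad \frac{\sigma^2}{\tau^2}\,\frac{\|s_S\|^2}{\beta^2}\le B_S\le\frac{\|s_S\|^2}{\beta^2}.
\end{equation}
Let $H$ have $n-1$ independent $\N(0,\Omega)$ rows, and let $W_0=ss^\top/\beta^2+H^\top H/n$. By the Cauchy--Binet formula, an $l\times l$ minor of $H^\top H$ has mean $(n-1)_l$ times the same minor of $\Omega$. We also have $\det(W+uu^\top)=\det W+u^\top\adj(W)u$. Hence, for $|S|=k$,
\begin{equation}\label{eq:D}
D_S:=\E\det(W_0)_{SS}=\frac{(n)_k}{n^k}\Big[\Big(1-\frac kn\Big)A_S+B_S\Big].
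\end{equation}

\begin{lemma}\label{lem:dens}
Let $h$ be as in Theorem~\ref{thm:comp}. Almost surely $\hv$ is unique and $r\neq0$. Put $\widehat x=\hv+\widehat s$. The direction $r/\|r\|$ is uniform and independent of $(\widehat x,\widehat\beta)$, which has density
\begin{equation}\label{eq:dens}
f(x,\beta)=\frac{2(n/2)^{n/2}}{\Gamma(n/2)}\Big(\frac n{2\pi}\Big)^{p/2}\frac{\zeta^{n-1}}{\sigma\beta^p}
\exp\Big\{-\frac n2\Big(\frac{\|s\|^2}{\beta^2}+\frac{a^2}{\sigma^2}\Big)\Big\}\sum_Sw_SD_S .
\end{equation}
Given $(\widehat x,r)$, the matrix $W=G^\top G/n$ has the law of $W_0$ reweighted by $\det(I-J+W_0J)$.
\end{lemma}

\begin{proof}
Since $\rho$ has a unique minimizer $v_0$, its sublevel sets are compact, and so minimizers $\hv$ exist. They all have the same $r$ and $\widehat s$. If $r=0$, then $\hv=v_0$ and $\sigma z=Gv_0$, which is a null event. The law of $r$ is rotation invariant, so $r_1\ne0$ almost surely.

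The optimality conditions are
\[
G^\top r=ns(x),\qquad \sigma z=r+Gv(x).
\]
Let $G_1$ be the first row of $G$, and let $G'$ consist of the other rows. When $r_1\neq0$, these equations determine $(G_1,z)$ from $(x,r,G')$. This defines a locally Lipschitz map $\Phi:(x,r,G')\mapsto(G,z)$ between spaces of dimension $np+n$. Differentiating at fixed $G'$ gives
\[
r_1\,dG_1=n(I-J)\,dx-G^\top dr,\qquad \sigma\,dz-e_1\ip v{dG_1}=GJ\,dx+dr .
\]
By taking a Schur complement, the Jacobian of $\Phi$ is $n^p\det(I-J+WJ)/(|r_1|^p\sigma^n)$. It is nonnegative by \eqref{eq:expand}.

We use the area formula \cite[Chapter 3]{EG}. It shows first that almost every $(G,z)$ has countably many preimages. The set of minimizers is convex, so it is a single point. It then shows that the density of $(\widehat x,r,G')$ is the Gaussian density of $(G,z)$ times the Jacobian.

Write $G=nrs^\top/\|r\|^2+H$, where the columns of $H$ lie in $r^\perp$. Identify $r^\perp$ with $\R^{n-1}$ and put $\|r\|=\sqrt n\beta$. Then $dG'=(|r_1|/\|r\|)^p\,dH$, and
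\[
\|G\|_F^2=\frac{n\|s\|^2}{\beta^2}+\|H\|_F^2,\qquad \sigma^2\|z\|^2=na^2+\|Hv\|^2,\qquad W=\frac{ss^\top}{\beta^2}+\frac{H^\top H}n .
\]
Since $I+vv^\top/\sigma^2=\Omega^{-1}$, the weight $\exp(-\|H\|_F^2/2-\|Hv\|^2/(2\sigma^2))$ is $(2\pi)^{(n-1)p/2}(\sigma/\tau)^{n-1}$ times the density of $n-1$ independent $\N(0,\Omega)$ rows. This proves the last assertion. Integrating out $H$ gives the density of $(\widehat x,r)$:
\[
\frac{n^{p/2}}{(2\pi)^{(n+p)/2}\,\sigma\,\tau^{n-1}\beta^p}\exp\Big\{-\frac n2\Big(\frac{\|s\|^2}{\beta^2}+\frac{a^2}{\sigma^2}\Big)\Big\}\sum_Sw_SD_S .
\]
It depends on $r$ only through $\beta$. Passing to polar coordinates multiplies it by $2(\pi n)^{n/2}\beta^{n-1}/\Gamma(n/2)$, and gives \eqref{eq:dens}.
\end{proof}

\subsection{The likelihood ratio: proof of Theorem~\ref{thm:comp}}

Regard $\bg=\Psi$ as an injective, locally Lipschitz function of $(x,\beta)$. Differentiating \eqref{eq:kkt} gives
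\[
\frac{dg}{\sqrt n}=\Big(\frac{I-J}\beta+\frac{\Omega J}\tau\Big)dx-\frac s{\beta^2}\,d\beta,\qquad
\frac{\sigma\,dg_0+\ip v{dg}}{\sqrt n}=-\frac{s^\top J\,dx}\beta-d\beta .
\]
By a Schur complement and \eqref{eq:expand}, the absolute Jacobian is
\[
\frac{n^{(p+1)/2}}{\sigma\beta^p}\det\Big(I-J+\Big(\zeta\Omega+\frac{ss^\top}{\beta^2}\Big)J\Big)
=\frac{n^{(p+1)/2}}{\sigma\beta^p}\sum_Sw_S\,\zeta^{|S|-1}(\zeta A_S+B_S)>0 .
\]
Expanding \eqref{eq:Psi} and using $\ip sv/\beta=a-\beta$, we find
\[
\|\bg\|^2/n=\|s\|^2/\beta^2+a^2/\sigma^2+1-2\zeta .
\]
By the area formula, $L(\Psi)$ is $f$ divided by the product of the Jacobian and the Gaussian density at $\Psi$. To simplify the ratio, use the identities
\[
\zeta^{n-1}e^{-n\zeta}\frac{(n)_k}{n^k}=\frac{n!}{n^n}\,\zeta^{k-1}\Po_{n\zeta}(n-k),\qquad
\Big(1-\frac kn\Big)\Po_{n\zeta}(n-k)=\zeta\,\Po_{n\zeta}(n-k-1).
\]
The result is
\begin{equation}\label{eq:exact}
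L(\Psi)=c_n\,\frac{\sum_Sw_S\,\zeta^{|S|-1}\big[\zeta A_S\,\Po_{n\zeta}(n-|S|-1)+B_S\,\Po_{n\zeta}(n-|S|)\big]}{\sum_Sw_S\,\zeta^{|S|-1}\big[\zeta A_S+B_S\big]},
\end{equation}
where
\[
c_n=\frac{2(n/2)^{n/2}}{\Gamma(n/2)}\sqrt{\frac{2\pi}n}\;e^{n/2}\,\frac{n!}{n^n}=2\sqrt{\pi n}\;e^{\varpi(n)-\varpi(n/2)}\le2\sqrt{\pi n}.
\]
Here $\varpi$ is the remainder in Stirling's formula for $\log\Gamma$, which is decreasing.

Thus $L/c_n$ is a weighted average of Poisson probabilities. This gives $L\le4\sqrt n$, and also \eqref{eq:Llasso}. Fourier inversion and $1-\cos t\ge2t^2/\pi^2$ on $[-\pi,\pi]$ give
\[
\Po_\mu(j)\le\frac1{2\pi}\int_{-\pi}^\pi e^{-\mu(1-\cos t)}dt\le\sqrt{\pi/(8\mu)} .
\]
Hence $L\le\pi/\sqrt{2\zeta}$, which completes \eqref{eq:L}. The other assertions are in Lemma~\ref{lem:dens}.\qed

\subsection{The fixed-point parameters: proof of Lemma~\ref{lem:fp}}\label{sec:fp}

We use the variational description of \cite[Section 6]{CMW} and a version of the width trade-off in the supplement of that paper. Norms and inner products in this subsection are those of $L^2$. Note that $p\le n/\Delta_{\min}$. Let
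\[
\mathcal E(v)=\frac12\Big(\sqrt{\sigma^2+\|v\|^2}-\frac{\ip gv}{\sqrt n}\Big)_+^2+\lambda\mathcal N(v),\qquad
\mathcal N(v)=\frac{\E\|\theta^*+\Sigma^{-1/2}v\|_1-\|\theta^*\|_1}{\sqrt n}.
\]
By \eqref{eq:fp}, $v^f$ satisfies the optimality conditions of this convex functional. Also $|\mathcal N(v)|\le C\|v\|$ and $\mathcal N(v)\ge\E F(v)/\sqrt n-C$.

We claim that every $v\in L^2$ satisfies
\begin{equation}\label{eq:dich}
\ip gv/\sqrt n\le(1-c)\|v\|\qquad\text{or}\qquad \mathcal N(v)\ge c\|v\|-C .
\end{equation}
If $\delta\ge1+\Delta_{\min}$, the first alternative holds by Cauchy--Schwarz. So let $\delta\le2$, and fix a small constant $\vartheta>0$. If $\E F(v)>\vartheta\sqrt p\|v\|$, the second alternative holds. Otherwise we consider the support $S$ of $\bar\theta$.

If $|S|\ge\vartheta p$, put $v'=v-\vartheta\sqrt p\,\|v\|\,|S|^{-1}\Sigma^{1/2}\sign\bar\theta$. Then $\E F(v')\le0$ and $\|v'\|\le(1+C\sqrt\vartheta)\|v\|$. Hence
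\[
\ip gv=\ip g{v'}\le\sqrt p\,\mathcal G\,(1+C\sqrt\vartheta)\|v\|,\qquad\text{where } p\,\mathcal G^2\le n(1-\Delta_{\min}/2).
\]
If $|S|<\vartheta p$, then $w=\Sigma^{-1/2}v$ satisfies $\E\|w\|_1\le\E F(v)+2\E\|w_S\|_1\le C\sqrt{\vartheta p}\,\|v\|$. Splitting each coordinate of $\Sigma^{1/2}g$ at level $\vartheta^{-1/4}$ gives
\[
\ip gv=\ip{\Sigma^{1/2}g}w\le\vartheta^{-1/4}\E\|w\|_1+C\vartheta^{1/4}\sqrt p\,\|w\|\le C\vartheta^{1/4}\sqrt n\,\|v\|.
\]
For small $\vartheta$, both cases give the first alternative. This proves \eqref{eq:dich}.

If $v^f$ satisfies the first alternative, then $c\|v^f\|^2-C\|v^f\|\le\mathcal E(v^f)\le\mathcal E(0)=\sigma^2/2$. So $\|v^f\|\le C$.

Otherwise $\delta<1+\Delta_{\min}$, and we claim that $\mathcal E(v^f)\le C\lambda$. For $\lambda\ge\lambda_{\min}$, compare with $v=0$. For smaller $\lambda\in\Lambda$ we have $\delta\le1-\Delta_{\min}$. In that case compare with $v=\sigma\delta(1-\delta)^{-1/2}g/\sqrt n$, which has bounded norm and makes the first term of $\mathcal E$ vanish. The second alternative now gives $\lambda(c\|v^f\|-C)\le C\lambda$. In all cases $\tau^*\le C$.

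Finally suppose $\zeta^*\le1/2$, so that $\E\|\hth^f\|_0\ge n/2$. The optimality condition for $\hth^f$ is
\begin{equation}\label{eq:fkkt}
\zeta^*(\tau^*g/\sqrt n-v^f)=\lambda\Sigma^{-1/2}t^f/\sqrt n,\qquad t^f\in\partial\|\hth^f\|_1 .
\end{equation}
The left side has norm at most $C\zeta^*$, and the right side has norm at least $\lambda/\sqrt{2\kappa_{\max}}$. So $\zeta^*\ge c\lambda$. When $\zeta^*>1/2$ this bound is immediate.\qed

\subsection{The auxiliary problem: proof of Proposition~\ref{prop:aux}}

By scaling we may take $\tau^*=1$, so that $c\le\sigma\le1$. Under (B) this uses Lemma~\ref{lem:fp}.

\paragraph*{A strongly convex modification.}
Put $N(v)=\|\bv\|$ if $\|\bv\|\le2$, and $N(v)=1+\|\bv\|^2/4$ otherwise. Then
\[
\nabla N(v)=\frac v{\min(\|\bv\|,2)},\qquad \frac{\sigma^2}8I\preceq\nabla^2N\preceq\frac1\sigma I,\qquad \|\bv\|\le N(v)\le\frac{1+\|\bv\|^2}2 .
\]
Let $v(\bg)$ minimize $\frac12(N(v)-\ip\bg\bv/\sqrt n)_+^2+\rho(v)$, and let $b(\bg)$ be the value of the positive part there. Then
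\[
s:=b\,(g/\sqrt n-\nabla N(v))\in\partial\rho(v).
\]
The minimizer is unique. Indeed, if $b>0$ the objective is strictly convex near $v$, and if $b=0$ then $v=v_0$. Comparison with $v_0$ shows that $v(\cdot)$ is locally bounded. By uniqueness, $v(\cdot)$ and $b(\cdot)$ are continuous. If $b>0$ and $\|\bv\|\le2$, then \eqref{eq:kkt} holds and $\bg=\Psi(v,s,b)$.

\begin{lemma}\label{lem:two}
Let $v=v(\bg)$ and $b=b(\bg)$. Suppose that $\bg'\in\R^{p+1}$, $v',e\in\R^p$ and $b'>0$ satisfy
\[
s':=b'\big(g'/\sqrt n-\nabla N(v')-e\big)\in\partial\rho(v').
\]
Put $e'=N(v')-\ip{\bg'}{\bv'}/\sqrt n-b'$, $d=\|v-v'\|$, $R=\|\bg-\bg'\|/\sqrt n$ and $\nu=\sigma^2/16$. Then
\begin{equation}\label{eq:two}
\nu(b+b')d^2+(b-b')^2\le(b-b')e'+b'(\|e\|+R)d+|b-b'|\,\|\bv'\|R .
\end{equation}
\end{lemma}

\begin{proof}
Write $m=\ip\bg\bv/\sqrt n$ and $m'=\ip{\bg'}{\bv'}/\sqrt n$. We have the identity
\[
\frac{\ip{bg-b'g'}{v-v'}}{\sqrt n}=(b-b')(m-m')+\frac{\ip{\bg-\bg'}{\,b'(\bv-\bv')-(b-b')\bv'}}{\sqrt n}.
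\]
Strong convexity of $N$ gives
\[
\ip{b\nabla N(v)-b'\nabla N(v')}{v-v'}\ge(b-b')(N(v)-N(v'))+\nu(b+b')d^2 .
\]
Moreover $(b-b')(m-N(v))\le-b(b-b')$. This is an equality when $b>0$, and follows from $m\ge N(v)$ when $b=0$. Insert these three facts and $N(v')-m'=b'+e'$ into the monotonicity inequality $\ip{s-s'}{v-v'}\ge0$.
\end{proof}

The lemma applies with $v'=v^f(g')$, $b'=\zeta^*$ and $e=v^f-\nabla N(v^f)$. For this choice write
\[
e_\tau=\|\bv^f\|-1,\qquad e_\beta=e'=N(v^f)-\ip{\bg'}{\bv^f}/\sqrt n-\zeta^* .
\]
The formula for $\nabla N$ gives $\|e\|\le|e_\tau|$. Let $\bg'\sim\gamma$. We have $\E\|\bv^f\|^2=1$, so the Poincar\'e inequality gives $\E\|\bv^f\|\ge1-1/n$. By \eqref{eq:fp}, $\E e_\beta=\E N(v^f)-1$. Therefore
\begin{equation}\label{eq:errs}
|\E e_\beta|\le1/n,\qquad \E e_\tau^2\le2/n,\qquad \P(|e_\tau|>\eps)\le Ce^{-cn\eps^2}.
\end{equation}

\paragraph*{Proof under {\rm(A)}.}
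When $p\gg n$ we have no concentration bound for $e_\beta$. The following argument uses only its mean.

Let $b_0$ be a median of $b(\bg)$, and put $\mathcal M=\{\bg:b(\bg)=b_0\}$ and $\Delta=b_0-\zeta^*$. Continuity of $b$ and Gaussian isoperimetry give
\[
\P(\mathrm{dist}(\bg',\mathcal M)>t)\le\P(|\N(0,1)|>t).
\]
So $R=\mathrm{dist}(\bg',\mathcal M)/\sqrt n$ satisfies $\E R^2\le1/n$. Define
\[
Q(\bg')=\min_{\bg\in\mathcal M}\big\{\|v(\bg)-v^f(g')\|+\|\bg-\bg'\|/\sqrt n\big\}.
\]
This function is $2/\sqrt n$-Lipschitz.

Apply \eqref{eq:two} with $\bg$ a point of $\mathcal M$ nearest to $\bg'$. Use $Q\le d+R$ and $(|e_\tau|+R)d\le\nu d^2/2+(|e_\tau|+R)^2/(2\nu)$. We obtain
\[
\frac{\nu\zeta^*}4Q^2+\Delta^2\le\Delta e_\beta+C(e_\tau^2+R^2)+|\Delta|\,\|\bv^f\|R .
\]
Since $\Delta$ is deterministic, taking expectations and using \eqref{eq:errs} gives
\[
c\,\E Q^2+\Delta^2\le2|\Delta|/\sqrt n+C/n .
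\]
Hence $|\Delta|+\E Q\le C/\sqrt n$. In particular $\zeta^*/2\le b_0\le2$, and Gaussian concentration gives $\P(Q>\eps)\le Ce^{-cn\eps^2}$.

Now fix $\bg$ with $Q(\bg)\le\eps$ and $|e_\tau|\le\eps$. Let $\bg_1\in\mathcal M$ attain the minimum defining $Q(\bg)$, and note that $\|\bv(\bg_1)\|\le2$. Apply Lemma~\ref{lem:two} with $(\bg',v',b')=(\bg_1,v(\bg_1),b_0)$, for which $e=0$ and $e'=0$. It gives
\[
\nu b_0d^2+(b-b_0)^2\le b_0\eps d+2\eps|b-b_0| ,
\]
so $d+|b-b_0|\le C\eps$. It follows that $\|v(\bg)-v^f(g)\|$, $|\,\|\bv(\bg)\|-1|$ and $|b(\bg)/\zeta^*-1|$ are all at most $C\eps$. For small $\eps$ this means that $\bg\in\cA_{C\eps}$.

\paragraph*{Proof under {\rm(B)}.}
If $\zeta^*\ge\sigma^2/2$, then (A) holds. So assume $\zeta^*<\sigma^2/2$, and put $\alpha^*=\lambda/\zeta^*$. By \eqref{eq:fp} and \eqref{eq:fkkt},
\[
\frac{\sigma^2}2\le\sigma^2-\zeta^*=\E\ip{g/\sqrt n-v^f}{v^f}\le C\alpha^* .
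\]
Thus $\alpha^*\ge c$.

The norms $\|g\|/\sqrt n$, $\|v^f\|$ and $\|g/\sqrt n-v^f\|$ are $n^{-1/2}$-Lipschitz in $g$. They have bounded means because $p\le Cn$. By polarization, $\ip g{v^f}/\sqrt n$ concentrates. Together with \eqref{eq:errs}, this shows that $|e_\tau|+|e_\beta|\le\eps$ with probability at least $1-Ce^{-cn\eps^2}$.

Next, for a small constant $c_0$, with probability at least $1-Ce^{-cn}$,
\begin{equation}\label{eq:sparseevent}
\|\theta^*+\Sigma^{-1/2}v\|_0\le c_0n\quad\Longrightarrow\quad \ip\bg\bv/\sqrt n<\|\bv\|/4 .
\end{equation}
Indeed, for each support the vectors $\bv$ lie in a subspace of dimension at most $c_0n+1$. The projection of $\bg$ on this subspace has norm at least $\sqrt n/4$ with probability at most $e^{-n/128}$. There are at most $\exp(c_0n\log(C/c_0))$ supports.

We work on these two events, with $\bg'=\bg$. If $b=0$, then $\theta^*+\Sigma^{-1/2}v=0$ and $\ip\bg\bv/\sqrt n\ge\|\bv\|$, contrary to \eqref{eq:sparseevent}. So we may put $\alpha=\lambda/b$. For a subgradient $t$ of the $\ell_1$-norm at $\theta^*+\Sigma^{-1/2}v$, we have $g/\sqrt n-\nabla N(v)=\alpha\Sigma^{-1/2}t/\sqrt n$. Comparing with \eqref{eq:fkkt},
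\[
\|\alpha t-\alpha^*t^f\|/\sqrt n\le C\|\nabla N(v)-v^f\|\le C(d+|e_\tau|).
\]

If $\alpha>\alpha^*$, then $b<\zeta^*\le\sigma/2$, so $\ip\bg\bv/\sqrt n=N(v)-b\ge\|\bv\|/2$. By \eqref{eq:sparseevent}, $|t_j|=1$ for at least $c_0n$ coordinates. If $\alpha\le\alpha^*$, we use instead
\[
\ip\bg{\bv^f}/\sqrt n=N(v^f)-\zeta^*-e_\beta\ge\|\bv^f\|/4 ,
\]
which shows that $|t^f_j|=1$ for at least $c_0n$ coordinates. In both cases $\|\alpha t-\alpha^*t^f\|\ge\sqrt{c_0n}\,|\alpha-\alpha^*|$. Therefore
\[
\frac{|b-\zeta^*|}{b+\zeta^*}=\frac{|\alpha-\alpha^*|}{\alpha+\alpha^*}\le C(d+\eps).
\]
Divide \eqref{eq:two}, with $R=0$, by $b+\zeta^*$. This gives $\nu d^2\le C(d+\eps)\eps+\eps d$. Hence $d\le C\eps$ and $|b/\zeta^*-1|\le C\eps$, so that $\bg\in\cA_{C\eps}$.\qed

\section{Proofs of the main results}

\subsection{The coupling: proof of Theorem~\ref{thm:main}}

We use F\"ollmer's drift; see \cite{Lehec}. Reweight Wiener measure on $[0,1]$ by the bounded density $L$ of the endpoint. Under the new measure the endpoint has the law of $\hg$, so we identify the two. There are a Brownian motion $B$ and an adapted process $u$ such that
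\[
\hg=B_1+\int_0^1u_t\,dt,\qquad \log L(\hg)=\int_0^1\ip{u_t}{dB_t}+\frac12\int_0^1\|u_t\|^2dt .
\]
The nonnegative local martingale $\exp(-\frac12\int\ip u{dB}-\frac18\int\|u\|^2)$ has mean at most one. With $\bg=B_1\sim\gamma$, this gives
\[
\E\big[L(\hg)^{-1/2}\exp(\|\hg-\bg\|^2/8)\big]\le1 .
\]
Since $L\le C$ on $\cA_{c'}$, Markov's inequality, Proposition~\ref{prop:aux} and \eqref{eq:transfer} show that
\begin{equation}\label{eq:good}
\hg\in\cA_\eps\quad\text{and}\quad\|\hg-\bg\|\le\sqrt n\,\eps
\end{equation}
with probability at least $1-Ce^{-cn\eps^2}$. Draw $(X,y)$ from its conditional law given $\hg$, independently of $B$. Because $v^f$ is $\tau^*/\sqrt n$-Lipschitz, \eqref{eq:good} implies $\|\hv-v^f(g)\|\le2\eps\tau^*$.

Let $\chi$ be an independent chi variable with $n$ degrees of freedom, and put $\xi=\chi r/\|r\|$. By Theorem~\ref{thm:comp}, $\xi$ is standard Gaussian and independent of $g$. Moreover
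\[
\|r-\tau^*\zeta^*\xi\|/\sqrt n=|\widehat\beta-\tau^*\zeta^*\chi/\sqrt n| .
\]
This is at most $2\eps\tau^*$ when \eqref{eq:good} holds and $|\chi/\sqrt n-1|\le\eps$. The first assertion follows. The second follows from it by Gaussian concentration of $\phi(\hth^f)$.\qed

\subsection{Sparsity and debiasing: proof of Theorem~\ref{thm:sparse}}

Let $0\le j\le n$ and $cn\le\mu\le3n$. Then
\[
\Po_\mu(j)=\Po_j(j)\,e^{-(j\log(j/\mu)-j+\mu)}\le(j+1)^{-1/2}e^{-(j-\mu)^2/(6n)}.
\]
Treating $j\ge\mu/2$ and $j<\mu/2$ separately gives $\sqrt n\,\Po_\mu(j)\le Ce^{-(j-\mu)^2/(12n)}$. By \eqref{eq:Llasso}, $L\le Ce^{-cn\eps^2}$ on the part of $\cA_{c'}$ where $|1-k/n-\zeta|>\eps$. Therefore, with $\zeta=\widehat\beta/\|(\sigma,\hv)\|$,
\begin{equation}\label{eq:Z2}
\P(|\hz-\zeta|>\eps)\le Ce^{-cn\eps^2}.
\end{equation}
On \eqref{eq:good} we have $|\zeta-\zeta^*|\le C\eps$. This gives the bounds on $k/n$ and on $\htau=\widehat\beta/\hz$.

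By \eqref{eq:kkt}, with $\hg_{1:p}$ denoting the last $p$ coordinates of $\hg$,
\begin{equation}\label{eq:db}
\Sigma^{1/2}(\hth^{\rm d}-\theta^*)=\hv+\frac{\widehat s}{\hz}=\frac{\htau}{\sqrt n}\,\hg_{1:p}+\frac{\hz-\zeta}{\hz}\,\hv .
\end{equation}
Subtract $\tau^*g/\sqrt n$. The last bound now follows from \eqref{eq:good}, \eqref{eq:Z2} and $\P(\|g\|>\sqrt p+\sqrt n)\le e^{-n/2}$.\qed

\subsection{Uniform control over $\lambda$: proof of Theorem~\ref{thm:unif}}

Write $m_\lambda=\E\phi(\hth^f_\lambda)$ and $\tau_\lambda=\|(\sigma,\hv_\lambda)\|$. Apply \eqref{eq:transfer} to the union of $\cA_\eps^c$ and $\{|\phi(\hth^f_\lambda)-m_\lambda|>\eps\}$. By Lemma~\ref{lem:fp} and Proposition~\ref{prop:aux},
\begin{equation}\label{eq:point2}
\P\big(|\phi(\hth_\lambda)-m_\lambda|>\eps\ \text{ or }\ \tau_\lambda>2\tau_{\max}\big)\le C\min(\lambda^{-1/2},\sqrt n)\,e^{-cn\eps^2}.
\end{equation}
This proves \eqref{eq:point}.

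For \eqref{eq:unif}, put $u=\exp(c_1n\eps^2)$ with $c_1$ small. We may assume $u\ge n$. Otherwise $\eps^{-1}e^{-c_1n\eps^2/4}\ge c\,n^{1/4}/\sqrt{\log n}\ge c$, and the claim is trivial.

\paragraph*{The speed of the path.}
Almost surely the Lasso path is unique, continuous and piecewise linear with finitely many pieces, and the active columns are linearly independent \cite{Tib}. Let $W_U$ be the compression of $W=G^\top G/n$ to the active subspace $U$, and let $s_U$ be the projection of $\widehat s$ on $U$. We drop the hat on $\beta$. Since $\widehat s=\lambda\Sigma^{-1/2}t/\sqrt n$ with $t\in\partial\|\hth\|_1$,
\[
\|\widehat s\|\le C\lambda,\qquad \|s_U\|^2\ge c\lambda^2k/n .
\]
On each piece of the path, $s_U/\lambda$ is constant. Differentiating the optimality conditions shows that, away from the kinks, the speed $\|d\hv/d\lambda\|$ equals
\[
V(\lambda):=\|W_U^{-1}s_U\|/\lambda .
\]

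Let $\mathcal W$ be the event that all $m=\min(n,p)$ singular values of $G$ are at least $u^{-4}$. For an $m\times m$ submatrix $G_0$ we have $\|G_0^{-1}\|_F^2=\sum_id_i^{-2}$, where $d_i$ is the distance from row $i$ to the span of the others. Each $d_i$ has the law of $|\N(0,1)|$. Hence $\P(\mathcal W^c)\le n^{3/2}u^{-4}\le u^{-2}$.

We claim that for each $\lambda\in\Lambda$,
\begin{equation}\label{eq:speed}
\E\big[V(\lambda)^2\,\mathbf 1_{\mathcal W}\,\mathbf 1\{\tau_\lambda\le3\tau_{\max}\}\big]\le Cu^{19}.
\end{equation}
If $p\le n$, then $V\le Cnu^8$ on $\mathcal W$, and the claim holds.

Let $p>n$. On $\mathcal W$ we have $\|\widehat s\|\ge u^{-4}\beta/\sqrt n$, so that $\beta^2/\lambda^2\le Cu^9$. Since $W\succeq\widehat s\,\widehat s^\top/\beta^2$,
\[
V^2\le\lambda^{-2}\|W_U^{-1}\|_{\rm op}\;s_U^\top W_U^{-1}s_U\le(\beta^2/\lambda^2)\tr W_U^{-1}.
\]
Let $S$ index a basis of $U$. Then $\tr W_U^{-1}\cdot\det W_U$ is the sum of the principal minors of order $k-1$. So Lemma~\ref{lem:dens} gives
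\[
\E\big[\tr W_U^{-1}\mid\widehat x,r\big]=\sum_{i\in S}D_{S\setminus\{i\}}/D_S .
\]
By \eqref{eq:AB} and \eqref{eq:D}, each term is at most $n\tau_\lambda^2/\sigma^2$ if $k<n$. If $k=n$, each term is at most $(n+\beta^2/\|s_U\|^2)\tau_\lambda^2/\sigma^2$, and $\beta^2/\|s_U\|^2\le C\beta^2/\lambda^2$.

The event $\{\beta^2/\lambda^2\le Cu^9,\ \tau_\lambda\le3\tau_{\max}\}$ is determined by $(\widehat x,r)$. On it, the conditional mean of $V^2$ is at most $Cu^9\cdot n(n+u^9)\le Cu^{19}$. This proves \eqref{eq:speed}.

\paragraph*{The net argument.}
Choose at most $Cu^{23}$ points $\lambda_i\in\Lambda$ such that every $\lambda\in\Lambda$ is within $u^{-23}$ of one of them. Let $\mathcal U$ be the event that
\[
\int_\Lambda V(\lambda)^2\,\mathbf 1\{\tau_\lambda\le3\tau_{\max}\}\,d\lambda\le u^{21},
\]
and that $|\phi(\hth_{\lambda_i})-m_{\lambda_i}|\le\eps$ and $\tau_{\lambda_i}\le2\tau_{\max}$ for all $i$. For $c_1$ small, the right side of \eqref{eq:point2} is at most $u^{-25}$. By \eqref{eq:speed}, Markov's inequality and a union bound, $\P(\mathcal U^c)\le Cu^{-2}\le u^{-1}$.

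On $\mathcal U$, follow the path from $\lambda_i$ over a distance at most $u^{-23}$. As long as $\tau_\lambda\le3\tau_{\max}$, Cauchy--Schwarz shows that $\hv$ moves by at most $u^{-1}\le1/n$. So $\tau_\lambda$ never reaches $3\tau_{\max}$. Hence $|\phi(\hth_\lambda)-m_{\lambda_i}|\le2\eps$ whenever $|\lambda-\lambda_i|\le u^{-23}$.

For each such $\lambda$, the events $\mathcal U$ and $\{|\phi(\hth_\lambda)-m_\lambda|\le\eps\}$ both have probability greater than $1/2$. They therefore intersect, and so $|m_\lambda-m_{\lambda_i}|\le3\eps$. Thus on $\mathcal U$ the error is at most $5\eps$ for all $\lambda\in\Lambda$.\qed

\subsection{Optimality: proof of Proposition~\ref{prop:lower}}

Let every entry of $\theta^*$ equal $T>0$. Then (B) holds with $\bar\theta=\theta^*$, because $\delta=2$ and $\mathcal G\le1$. Put $u_0=(1,\dots,1)/\sqrt p$ and $Y=(X^\top X)^{-1}$. Choose $T=T(n)$ so large that, outside an event of probability $e^{-3n}$, all entries of $\hth_\lambda$ are positive for all $\lambda\le\lambda_{\max}$. Then
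\begin{equation}\label{eq:ols}
\hth_\lambda-\theta^*=YX^\top z-\lambda\sqrt{np}\;Yu_0 .
\end{equation}
Given $X$, the right side is Gaussian with covariance $Y$.

(a) With probability at least $1/2$ we have $Y_{11}\ge1/(X^\top X)_{11}\ge1/(2n)$. The claim follows from $\P(|\N(0,1)|>t)\ge ce^{-t^2}$. For bounded $n$ we increase $T$ if necessary.

(b) Take $m=\lfloor n^{1/4}\rfloor$ equally spaced points $\lambda_i$ spanning $[\lambda_{\min},\lambda_{\max}]$, and orthonormal vectors $u_1,\dots,u_m\perp u_0$. With probability tending to one, $cI\preceq nY\preceq CI$. Since $1/\ip{u_0}{Yu_0}\sim\chi^2_{n-p+1}$, \eqref{eq:ols} gives
\[
\max_i\big|\ip{u_0}{\hth_{\lambda_i}-\theta^*}+\sqrt2\lambda_i\big|=O_\P(n^{-1/2}).
\]
By rotation invariance, $\sum_{i\le m}n^2\ip{u_i}{Yu_0}^2=O_\P(m/n)$. Also $\sum_{i\le m}\ip{u_i}{YX^\top z}^2=O_\P(m/n)$. So $\max_i|\ip{u_i}{\hth_{\lambda_i}-\theta^*}|=O_\P(n^{-3/8})$.

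Let $w\asymp n^{-1/4}$ be half the spacing of the numbers $\sqrt2\lambda_i$. Define
\[
\psi_i(x)=\big(w-|\ip{u_0}x+\sqrt2\lambda_i|\big)_+,\qquad
\phi(\theta^*+x)=\sum_{i=1}^m\max\big\{-\psi_i(x),\,\min\{\ip{u_i}x,\psi_i(x)\}\big\}.
\]
The summands are $1$-Lipschitz and vanish outside disjoint open slabs, so $\phi$ is $1$-Lipschitz. With probability tending to one, $\phi(\hth_{\lambda_i})=\ip{u_i}{\hth_{\lambda_i}-\theta^*}$ for all $i$.

Given $X$, the projections of \eqref{eq:ols} that appear here are jointly Gaussian, with covariance at least $(c/n)I_m$. By Anderson's inequality, they all lie within $t/\sqrt n$ of prescribed centers with probability at most $\P(|\N(0,1)|\le Ct)^m$. This tends to zero when $t$ is a small multiple of $\sqrt{\log n}$.\qed

\subsection{A single coordinate: proof of Theorem~\ref{thm:clt}}

Put $u=\Sigma^{-1/2}a_n$, $\eta=\ip u\hv$, $\eta^*=\ip u{\E v^f}$, and
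\[
Z_0=\hg_0,\qquad Z_1=\ip u{\hg_{1:p}},\qquad Z_2=\sqrt n(\hz-\zeta).
\]
By \eqref{eq:transfer} and \eqref{eq:Z2}, the $Z_i$ are tight. We may pass to a subsequence along which $\sigma,\tau^*,\zeta^*,\eta^*$ converge. By Theorems~\ref{thm:main} and~\ref{thm:sparse} and \eqref{eq:good}, each of $\tau-\tau^*$, $\htau-\tau^*$, $\zeta-\zeta^*$, $\hz-\zeta^*$ and $\eta-\eta^*$ is $o_\P(1)$. By \eqref{eq:db},
\[
T:=\sqrt n\ip{a_n}{\hth^{\rm d}-\theta^*}=\tau^*Z_1+\eta^*Z_2/\zeta^*+o_\P(1).
\]
In particular $\ip{a_n}{\hth-\hth^{\rm d}}=\eta^*+o_\P(1)$. It therefore suffices to show that $T\Rightarrow\N(0,\mathcal V)$, where $\mathcal V=\lim(\tau^{*2}+\eta^{*2}/\zeta^*)$. We do this by exhibiting $T$ as the score of a nearby model.

\paragraph*{A nearby model.}
For bounded deterministic $q_0,q_1,q_2$, let $\P'$ be the model with
\[
\sigma'=\sigma-\frac{q_0}{\sqrt n},\qquad \theta^{*\prime}=\theta^*+\frac{q_1}{\sqrt n}\Sigma^{-1/2}u,\qquad n'=n+\lfloor q_2\sqrt n\rfloor,\qquad \lambda'=\lambda\sqrt{n/n'} .
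\]
It satisfies (B) with slightly changed constants. In both models the estimator minimizes $\frac12\|y-X\theta\|^2+\sqrt n\lambda\|\theta\|_1$. In both, we compute $v,s,\beta,x$ and the $Z_i$ from $(\hth,X^\top r,\|r\|)$ using the \emph{original} values $n,\sigma,\theta^*$.

Let $\bar q=(q_0,q_1u)$ and $\bv'=(\sigma',v')=\bv-\bar q/\sqrt n$. Let $\tau',a',A'_S,B'_S$ be computed from $(\bv',s,\beta)$. We repeat the proof of Lemma~\ref{lem:dens} with $n'$ rows, keeping the normalizations $s=G^\top r/n$ and $\beta=\|r\|/\sqrt n$. The density of $(x,\beta)$ under $\P'$ is
\[
f'=\frac{2(n/2)^{n'/2}}{\Gamma(n'/2)}\Big(\frac n{2\pi}\Big)^{p/2}\frac{(\beta/\tau')^{n'-1}}{\sigma'\beta^p}\,
e^{-\frac n2(\|s\|^2/\beta^2+a'^2/\sigma'^2)}\,
\frac{\Gamma(n')\,[(n'-k)A'_S+nB'_S]}{n^k\,\Gamma(n'-k+1)} .
\]

\paragraph*{Expansion of the likelihood ratio.}
Let $\mathcal R_K$ be the event that $|Z_0|,|Z_1|,|Z_2|,\tau$ and $1/\zeta$ are all at most $K$. The following expansions are uniform on $\mathcal R_K$ for fixed $K$. Put $\omega=\ip{\bar q}\bv/\tau$ and $Y=q_0Z_0+q_1Z_1$.

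By the formulas for $A_S,B_S$ and \eqref{eq:AB}, the factor in square brackets changes by a factor $1+o(1)$. So does $\sigma$.

From \eqref{eq:Psi}, $a/\sigma=\sigma/\tau-Z_0/\sqrt n$ and $\ip su/\beta=Z_1/\sqrt n-\eta/\tau$. Hence
\begin{equation}\label{eq:shift}
\frac{a'}{\sigma'}-\frac a\sigma=\frac{\omega-Y/\sqrt n}{\sigma'\sqrt n},
\end{equation}
and therefore
\[
-\frac n2\Big(\frac{a'^2}{\sigma'^2}-\frac{a^2}{\sigma^2}\Big)=-\frac{\sqrt n\,\omega}\tau+\frac Y\tau+\frac{Z_0\omega}\sigma-\frac{\omega q_0}{\sigma\tau}-\frac{\omega^2}{2\sigma^2}+o(1).
\]
Since $\tau'^2=\tau^2-2\tau\omega/\sqrt n+\|\bar q\|^2/n$,
\[
-(n'-1)\log\frac{\tau'}\tau=\frac{\sqrt n\,\omega}\tau+\frac{q_2\omega}\tau+\frac{2\omega^2-q_0^2-q_1^2}{2\tau^2}+o(1).
\]
For $l\asymp n$ and $j=O(\sqrt n)$ we have $\log\Gamma(l+j)-\log\Gamma(l)=j\log l+j^2/(2l)+o(1)$. So the remaining factors contribute
\[
(n'-n)\log\frac\zeta\hz+\frac{q_2^2}4-\frac{q_2^2}{2\hz}+o(1)=-\frac{q_2Z_2}\zeta+\frac{q_2^2}4-\frac{q_2^2}{2\zeta}+o(1).
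\]
The terms of order $\sqrt n$ cancel. In particular, $\log(f'/f)$ is bounded on $\mathcal R_K$.

Fix $t\in\R$ and choose
\[
q_0=-\frac{t\eta^*\tau^{*2}}{2\sigma},\qquad q_1=t\tau^{*2},\qquad q_2=-t\eta^* .
\]
Under $\P$ we then have $\omega=t\eta^*\tau^*/2+o_\P(1)$, and the coefficient $q_0/\tau+\omega/\sigma$ of $Z_0$ is $o_\P(1)$. Adding the three contributions gives
\begin{equation}\label{eq:lan}
\log(f'/f)=tT-t^2\mathcal V/2+o_\P(1).
\end{equation}

\paragraph*{Conclusion.}
Let $Z_0',Z_1',Z_2'$ be the variables defined with the parameters of $\P'$. They are tight under $\P'$, and so are $\tau'$ and $\tau'/\beta$. By \eqref{eq:Psi} and \eqref{eq:shift}, when $\tau'$ and $\beta$ are bounded,
\[
\max_i|Z_i-Z_i'|\le C\big(1+\max_i|Z_i|/\sqrt n\big).
\]
Hence $\lim_{K\to\infty}\liminf_n\P'(\mathcal R_K)=1$, and $f'/f$ is tight under $\P'$. By Le Cam's first lemma \cite[Lemma 6.4]{vdV}, every subsequential limit in law of $f'/f$ under $\P$ has mean one.

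By \eqref{eq:lan}, every subsequential limit $T_\infty$ of the tight sequence $T$ satisfies $\E e^{tT_\infty}=e^{t^2\mathcal V/2}$ for all $t\in\R$. Therefore $T\Rightarrow\N(0,\mathcal V)$.\qed

\end{document}
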